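# Global weak solutions and unconditional flocking for the Euler-alignment system with pressure and large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the isentropic Euler equations with pressure $\kappa\rho^\gamma$ and strongly singular alignment of order $\alpha$. For $2\le\gamma\le3$ and $\frac{2\gamma+2}{3\gamma-1}<\alpha<2$, we construct global weak solutions for all finite-energy data, on $\mathbb T^N$ and $\mathbb R^N$, in every dimension. Vacuum is allowed. On the torus the solutions flock exponentially fast, at a rate independent of the data. The key is a large-data smoothing estimate: $\rho^{\gamma-1}\in L^2_t\dot H^{1-\alpha/2}_x$.

## 1. Introduction

We study the system
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla(\kappa\rho^\gamma)=\rho(x)\int_{\mathbb R^N}\phi(x-y)\,(u(y)-u(x))\,\rho(y)\,dy,
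\end{aligned}\tag{1.1}
$$
with $\kappa>0$ and $\phi(z)=|z|^{-N-\alpha}$. The domain is either $\Omega=\mathbb T^N=\mathbb R^N/\mathbb Z^N$ with $\int\rho=1$, or $\Omega=\mathbb R^N$ with far-field state $(\rho,u)=(1,0)$. Other normalizations of the density and kernel reduce to these by rescaling.

### Previous results

Global existence for (1.1) was known for small data. See Chen–Tan–Tong [6] on the torus, Bai–Miao–Tan–Xue [2] in critical spaces on $\mathbb R^N$ for $1<\alpha<2$, Bai–Tan–Xue [3] for $\alpha\le1$, and Choi–Jung [7].

For large data, the closest results modify the system or are conditional.

- Constantin–Drivas–Shvydkoy [8] prove global regularity for $N=1$ after adding a local viscosity. For (1.1) itself, with $N=1$ and $\alpha>5/3$, they prove continuation provided no vacuum forms.
- Chaudhary–Koley–Wiedemann [5] obtain measure-valued solutions for $\gamma\ge2$, assuming that the approximate densities are uniformly bounded below.
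- Flocking is proved in [8] (with rate $\log t/t$, for $N=\gamma=1$) and by Tadmor [15], for solutions that are assumed to exist.

Without pressure, one-dimensional solutions away from vacuum are globally regular [9, 14]. Pressureless weak solutions were constructed for $N=1$, and conditionally for $N=2$, in [10]. For regular kernels, convex integration gives weak solutions [4].

### New results

Write $m=\rho u$ and $\delta_zf(x)=f(x+z)-f(x)$. Set
$$
\langle f,g\rangle=\frac12\int_\Omega\int_{\mathbb R^N}\phi(z)\,\delta_zf\cdot\delta_zg\;\rho(x)\rho(x+z)\,dz\,dx,\qquad [f]^2=\langle f,f\rangle,\qquad D=[u]^2,
$$
$$
E=\int_\Omega\frac{|m|^2}{2\rho}+\Pi(\rho),\qquad \Pi(\lambda)=\frac{\kappa}{\gamma-1}\big(\lambda^\gamma-1-\gamma(\lambda-1)\big).
$$
Finiteness of $E$ includes the condition that $m=0$ a.e. on $\{\rho=0\}$.

A *finite-energy weak solution* is a weakly continuous curve $(\rho,m):[0,\infty)\to L^2_{loc}\times L^{4/3}_{loc}$, with $\rho\ge0$, which takes the initial data and satisfies:

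- $E(t)+\int_0^tD\le E_0:=E(0)$ for every $t$;
- system (1.1) in distributions, where the alignment force acts on a test field $\psi$ as $-\langle u,\psi\rangle$.

No Young measures or defect measures appear.

**Theorem 1.** *Let $N\ge1$ and*
$$
2\le\gamma\le3,\qquad \frac{2\gamma+2}{3\gamma-1}<\alpha<2.\tag{1.2}
$$
*For all data $\rho_0\ge0$, $m_0$ with $E_0<\infty$, system (1.1) has a global finite-energy weak solution. For every $T$ it satisfies*
$$
\int_0^T\|\rho^{\gamma-1}\|^2_{\dot H^{1-\alpha/2}}\,dt\le C\big(E_0+T(E_0+E_0^2)\big).
$$

**Theorem 2.** *On $\mathbb T^N$, let $\bar u=\int m_0$ and $\mathcal E=\int\frac12\rho|u-\bar u|^2+\Pi(\rho)$. The solution constructed in Theorem 1 satisfies*
$$
\mathcal E(t)\le Ce^{-ct}\mathcal E(0),\qquad\int_0^\infty\|\rho^{\gamma-1}\|^2_{\dot H^{1-\alpha/2}}\,dt\le C\mathcal E(0).
$$

In both theorems $c,C>0$ depend only on $N,\alpha,\gamma,\kappa$.

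For $\gamma=3$, condition (1.2) is the whole range $1<\alpha<2$ of [2]. For $\gamma=2$ it is $6/5<\alpha<2$. Unlike the condition $\gamma>N/2$ of the Lions–Feireisl theory [11, 13], it does not depend on the dimension.

To my knowledge, this is the first global existence theorem for (1.1) without a smallness or a priori assumption, even for $N=1$. Uniqueness, smoothness, and exponents outside (1.2) are not treated.

### Method

There are two obstacles to compactness. The density may oscillate. Also, the dissipation degenerates at vacuum, so a vanishing amount of very fast gas could leave a defect in $\rho u\otimes u$. For degenerate Navier–Stokes equations these obstacles are handled with the Bresch–Desjardins entropy, as in [12]. No such entropy is known for (1.1) when $N\ge2$.

Let $X$ be, essentially, $\|\rho^{\gamma-1}\|^2_{\dot H^{1-\alpha/2}}$, and let $p$ be the pressure. We construct a vector field $V$, depending nonlinearly on $\rho$, and prove three inequalities that need no pointwise bounds on $\rho$. On the torus they read
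$$
X\lesssim\int\nabla p\cdot V,\qquad [V]^2\lesssim X,\qquad\Big|\int\nabla p\cdot g\Big|\lesssim X^{1/2}[g].
$$
Testing the momentum equation with $V$ and using the first two inequalities bounds $\int X\,dt$. This gives compactness of $\rho$. The third inequality lets us test with functions of $u$, which removes the fast gas.

Several ideas are borrowed. Testing with a potential of the density goes back to Lions [13]. Renormalization in the velocity is due to Lacroix-Violet and Vasseur [12]. We also use Favre's density-weighted averages, the heat-flow Bellman function method of harmonic analysis, and a hypocoercive correction of the energy.

## 2. The approximate system

Put $\sigma=1-\alpha/2\in(0,\frac12)$ and $\theta=\sigma/10$. Let $n$ be a large integer and $\varepsilon=e^{-n}$. We work on a torus of side $L$, with $L=1$ in the *periodic case* and $L=n$ in the *whole-space case*. Constants in $\lesssim$ and $\approx$ depend only on $N,\alpha,\gamma,\kappa$.

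In Sections 2–5, the symbols $\phi,\Pi,\langle\cdot,\cdot\rangle,[\cdot],E,D$ refer to the following regularized objects. The number $E_0$ remains the energy of the given data.

**Kernel.** Set
$$
\nu(s)=s^{\sigma-1}+n^{-1}s^{\theta-1},\qquad\phi(z)=|z|^{-N}\nu(|z|^2),\qquad\mu(s)=\frac1{s\nu(s)}.
$$
Thus we add a small alignment of order $2-2\theta$. We have
$$
\theta\le-\frac{s\mu'}{\mu}\le\sigma,\qquad\mu\le\min(s^{-\sigma},ns^{-\theta}),\qquad\mu\ge\tfrac12s^{-\theta}\ \text{ for }s\le1.\tag{2.1}
$$

**Pressure.** Set
$$
a(\lambda)=\kappa\gamma\Big(\frac{\lambda}{1+\lambda/n}\Big)^{\gamma-2},\qquad h(\lambda)=\int_0^\lambda a,\qquad p(\lambda)=\int_0^\lambda v\,a(v)\,dv,\qquad\Pi(\lambda)=\int_1^\lambda(h-h(1)).
$$
As $n\to\infty$, $p$ and $\Pi$ increase to the functions of Section 1. Moreover,
$$
0\le\lambda a'\le a,\qquad\min(\lambda,1)\lesssim a(\lambda)\lesssim\min(\lambda^{\gamma-2},n).\tag{2.2}
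$$
So $h$ and $p$ are convex, $h\ge\lambda a/2$, and $p\ge\lambda^2a/3$. With $\Lambda=\max(\lambda,r)$ it follows that
$$
\tfrac12a(\Lambda)|\lambda-r|\le|h(\lambda)-h(r)|\le a(\Lambda)|\lambda-r|,\qquad|p(\lambda)-p(r)|\ge\tfrac13\Lambda a(\Lambda)|\lambda-r|.\tag{2.3}
$$
Likewise $p\lesssim1+\Pi$, and
$$
(\lambda-1)^2\lesssim\Pi(\lambda)\approx a(1+|\lambda-1|)(\lambda-1)^2\lesssim|h(\lambda)-h(1)|^2\lesssim\Pi(\lambda)+\Pi(\lambda)^2.\tag{2.4}
$$
The function $\lambda\mapsto|h(\lambda)-h(r)|$ is within a factor 2 of the convex function $(h(\lambda)-h(r))_++a(r)(r-\lambda)_+$. Hence, for every probability measure $\pi$ on $[0,\infty)$,
$$
\Big|h\Big(\int\lambda\,d\pi\Big)-h(r)\Big|\le2\int|h(\lambda)-h(r)|\,d\pi.\tag{2.5}
$$

**Equations.** Let $q$ be the least even integer greater than $N+2$, and let $\mathcal Lf=-\mathrm{p.v.}\int\phi(z)\delta_zf\,dz$. We solve
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}m=\varepsilon\Delta\rho,\\
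&\partial_tm+\operatorname{div}(m\otimes u)+\nabla p(\rho)=m\mathcal L\rho-\rho\mathcal Lm+\varepsilon\Delta m-\varepsilon|u|^{q-2}u,
\end{aligned}\tag{2.6}
$$
with $u=m/\rho$. The term $m\mathcal L\rho-\rho\mathcal Lm$ is the alignment force.

Let $G_s(z)=(4\pi s)^{-N/2}e^{-|z|^2/4s}$. The initial data are $G_{1/n}*(\rho_0,m_0)$. In the whole-space case we first restrict the data to $[-n/2,n/2)^N$ and extend them periodically. For large $n$ these data are smooth with positive density. By Jensen's inequality their energy is at most $E_0$.

**Lemma 2.1.** *System (2.6) has a global smooth solution with $\rho>0$. With $F=\int\rho|\nabla u|^2+a(\rho)|\nabla\rho|^2$,*
$$
E'+D+\varepsilon F+\varepsilon\int|u|^q=0.\tag{2.7}
$$

*Proof.* Constants in this proof may depend on $n$, the data and the time interval. Identity (2.7) follows on multiplying (2.6) by $(h(\rho)-h(1)-|u|^2/2,\,u)$.

Fix $\beta\in(1-\theta,1)$ and put $\beta'=\beta-2+2\theta$. In Hölder–Zygmund spaces, $\mathcal L$ maps $C^\beta$ to $C^{\beta'}$. Multiplication $C^\beta\times C^{\beta'}\to C^{\beta'}$ is bounded because $\beta+\beta'>0$. The heat semigroup maps $C^{\beta'}$ to $C^\beta$ with integrable norm $O(t^{\theta-1})$. A contraction argument therefore gives a local solution, which is smooth by bootstrapping. It continues as long as $\|(\rho,m)\|_{C^\beta}+\|1/\rho\|_\infty$ stays bounded.

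Suppose the maximal time $T_*$ is finite. By (2.7), $u\in L^q_{t,x}$ up to $T_*$. Since $q>N+2$, Duhamel's formula and Hölder's inequality give
$$
\|\rho(t)\|_\infty^q\le C+C\int_0^t\|u\|_q^q\|\rho\|_\infty^q .
$$
So $\rho$ is bounded above.

By Aronson–Serrin [1], positive solutions of $\partial_t\rho=\operatorname{div}(\varepsilon\nabla\rho-\rho u)$ with $u\in L^q_{t,x}$, $q>N+2$, satisfy the parabolic Harnack inequality. Its constant depends on $u$ only through this norm. Since mass is conserved, $\rho$ is bounded below by a positive constant.

Test the equation for $u$ with $\rho|u|^{j-2}u$. Alignment and drag have good signs, so
$$
\frac1j\frac d{dt}\int\rho|u|^j\le C\int|u|^{j-2}|\nabla u|-\varepsilon\int\rho|u|^{j-2}|\nabla u|^2\le C\int|u|^{j-2}.
$$
Thus $u\in L^\infty_tL^j$ for all finite $j$, and Duhamel's formula bounds $\rho$ in $C^\beta$.

In the equation for $m$, the flux and drag are bounded in every $L^j$. The alignment force is linear in $m$ and bounded from $C^\beta$ to $C^{\beta'}$. Therefore
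$$
\|m(t)\|_{C^\beta}\le C+C\int_0^t(t-t')^{\theta-1}\|m(t')\|_{C^\beta}\,dt'.
$$
The singular Gronwall lemma bounds $m$ in $C^\beta$, a contradiction. ∎

By (2.7) and Hölder's inequality, the drag $Z=\varepsilon\int|u|^{q-1}$ satisfies
$$
n\int_0^TZ\,dt\le n(\varepsilon Tn^N)^{1/q}E_0^{1-1/q}\to0.\tag{2.8}
$$

## 3. Heat averages and the pressure force

In Sections 3 and 4 time is fixed. Write $\rho_s=G_s*\rho$, and likewise $m_s$, $p_s=G_s*p(\rho)$ and $(\rho g)_s$. For a smooth vector field $g$ define
$$
\tilde g_s=\frac{(\rho g)_s}{\rho_s},\qquad R_s=(\rho u\otimes u)_s-\rho_s\tilde u_s\otimes\tilde u_s\ge0,\qquad S_s=|\nabla^2\rho_s|+\frac{|\nabla\rho_s|^2}{\rho_s}.
$$
Let $H=h(\rho)$ be the enthalpy, and set
$$
A_s(x)=\int G_s(z)|\delta_zH(x)|\,dz,\qquad\omega(s)^2=\int G_s(z)\|\delta_zH\|_2^2\,dz,\qquad X=\int_0^\infty\omega^2\mu\,\frac{ds}s.
$$
By Plancherel, $\omega(s)^2=2\sum_\xi(1-e^{-s|\xi|^2})|\hat H(\xi)|^2$. So $\omega$ is nondecreasing, $\omega(2s)^2\le2\omega(s)^2$, and
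$$
\|\delta_zH\|_2\lesssim(1+|z|/\sqrt s)\,\omega(s),\qquad\|A_s\|_2\lesssim\omega(s).\tag{3.1}
$$
In particular,
$$
\int_{\mathbb R^N}\|\delta_zH\|_2^2\,\frac{\mu(|z|^2)}{|z|^N}\,dz\lesssim X.\tag{3.2}
$$

**Lemma 3.1.** *We have*
$$
\int_0^\infty\nu\,\|\rho_s\nabla\tilde g_s\|_2^2\,ds\lesssim[g]^2,\qquad\int_0^\infty\nu\,\|\rho_s\operatorname{tr}R_s\|_1\frac{ds}s\lesssim D,\tag{3.3}
$$
$$
\|a(\rho_s)S_s\|_2\lesssim\frac{\omega(s)}s,\qquad\|S_s\|_2\lesssim\frac1s\int G_{2s}(z)\|\delta_z\rho\|_2\,dz,\tag{3.4}
$$
$$
S_s\lesssim s^{-1}\log(e/s)\,\rho_s+G_4*\rho\qquad(s\le1).\tag{3.5}
$$
*If $b'=w$ and $\lambda|w'(\lambda)|\le w(\lambda)$, then*
$$
\Big|\int(\rho g)_s\cdot\nabla\big(\Delta b(\rho_s)+w(\rho_s)\Delta\rho_s\big)\Big|\lesssim\|w(\rho_s)S_s\|_2\,\|\rho_s\nabla\tilde g_s\|_2.\tag{3.6}
$$

*Proof.* The measure $d\pi_x=G_s(x-y)G_s(x-y')\rho(y)\rho(y')\,dy\,dy'$ has mass $\rho_s(x)^2$. Symmetrization gives
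$$
\rho_s^2\,\partial_i\tilde g_s=\int\frac{y_i-y_i'}{4s}\,(g(y)-g(y'))\,d\pi_x,\qquad\rho_s\operatorname{tr}R_s=\frac12\int|u(y)-u(y')|^2\,d\pi_x.
$$
Apply Cauchy–Schwarz to the first identity. Integration in $x$ replaces the two Gaussians by $G_{2s}(y-y')$. Now (3.3) follows from
$$
(1+|z|^2/s)G_{2s}\lesssim G_{4s},\qquad\int_0^\infty G_{4s}(z)\,\nu(s)\,\frac{ds}s\approx\phi(z).
$$

Derivatives of $G_s$ have mean zero, and $\int G_s(z)|\rho(x+z)-\rho_s(x)|\,dz\le2\rho_s(x)$. Using Cauchy–Schwarz for $|\nabla\rho_s|^2$, we get
$$
S_s(x)\lesssim\frac1s\int\Big(1+\frac{|z|^2}s\Big)G_s(z)\,|\rho(x+z)-\rho_s(x)|\,dz.
$$
This gives the second bound in (3.4). It also gives the first, since by (2.3) and (2.5)
$$
a(\rho_s(x))\,|\rho(x+z)-\rho_s(x)|\le2|\delta_zH(x)|+4A_s(x).
$$
For (3.5), split the integral at $|z|^2=C_Ns\log(e/s)$. If $C_N$ is large, then $s^{-1}(1+|z|^2/s)G_s\lesssim G_4$ outside this ball.

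Finally, with $r=\rho_s$ and $w=w(r)$, direct differentiation gives
$$
r\,\nabla(\Delta b(r)+w\Delta r)=\operatorname{div}\Big[\big(2rw\Delta r+(rw'+w)|\nabla r|^2\big)I-2w\nabla r\otimes\nabla r\Big].
$$
The bracket is $O(rwS_s)$. Multiplying by $\tilde g_s$ and integrating by parts proves (3.6). ∎

**Lemma 3.2 (pressure force).** *For every smooth $g$,*
$$
\Big|\int\nabla p(\rho)\cdot g\Big|\lesssim X^{1/2}[g].
$$

*Proof.* Let $J(s)=\int(\rho g)_s\cdot\nabla h(\rho_s)$. Then $J(0)=\int\nabla p(\rho)\cdot g$ and $J(\infty)=0$. The derivative $J'$ is the integral in (3.6) with $b=h$. By (3.4),
$$
|J'(s)|\lesssim s^{-1}\omega(s)\|\rho_s\nabla\tilde g_s\|_2 .
$$
Integrate in $s$, using Cauchy–Schwarz, (3.3) and $1/(s^2\nu)=\mu/s$. ∎

## 4. The multiplier

The lower bound on $\alpha$ in (1.2) is equivalent to $\sigma(3-\gamma)<2(\gamma-1)(1-2\sigma)$. Also $\sigma/(2\gamma-2)<1/4$. We can therefore fix $k$ with
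$$
\frac\sigma{2\gamma-2}<k<\frac14,\qquad k(3-\gamma)<1-2\sigma.\tag{4.1}
$$
Let $\eta_0\in(0,\frac12]$ be a constant, to be fixed in Lemma 4.1. For $0<s\le1$ define
$$
\eta_s=\eta_0s^k,\qquad w^s(\lambda)=\frac{a(\lambda+\eta_s)}{\lambda+\eta_s},\qquad b^s(\lambda)=\int_0^\lambda w^s,
$$
$$
V^s=\nabla G_s*b^s(\rho_s),\qquad V=\int_0^1\mu(s)V^s\,ds.
$$
By (2.2), $w^s(\lambda)$ is nonincreasing in both $s$ and $\lambda$. It satisfies $\lambda|\partial_\lambda w^s|\le w^s\le a(\lambda)/\lambda$.

Let $Y=\int\Pi(\rho)$. Put $Q=0$ in the periodic case and $Q=E_0+E_0^2$ in the whole-space case.

**Lemma 4.1 (coercivity).** *For a suitable $\eta_0=\eta_0(N,\alpha,\gamma,\kappa)$,*
$$
X\le C\int\nabla p(\rho)\cdot V+CQ.
$$
*In the periodic case we also have $Y\lesssim X$.*

*Proof.* **Step 1: a fixed weight.** Let $w>0$ be smooth and nonincreasing. Choose $b,P$ with $b'=w$ and $P''=pw'$, and define
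$$
\Phi_w(\lambda,r)=\int_r^\lambda\int_r^v\big(p'(v)+p'(v')\big)w(v')\,dv'\,dv.
$$
This is a positive linear functional of $w$, and
$$
\Phi_w(\lambda,r)\ge w(\max(\lambda,r))\,|\lambda-r|\,|p(\lambda)-p(r)|.\tag{4.2}
$$
Differentiation in $\lambda$ shows that
$$
\Phi_w(\lambda,r)=p(\lambda)(b(\lambda)-b(r))-P(\lambda)+P(r)+(P'(r)-p(r)w(r))(\lambda-r).
$$
Consequently
$$
\mathcal B_w(s):=\iint G_s(z)\,\Phi_w(\rho(x+z),\rho_s(x))\,dz\,dx=\int(pb-P)(\rho)-\int\big(p_sb(\rho_s)-P(\rho_s)\big).
$$
Differentiate in $s$ and integrate by parts:
$$
\mathcal B_w'=2\int w(\rho_s)\nabla p_s\cdot\nabla\rho_s+\int(p_s-p(\rho_s))\,w'(\rho_s)|\nabla\rho_s|^2\le2\int\nabla p_s\cdot\nabla b(\rho_s).
$$
The inequality uses $w'\le0$ and Jensen's inequality $p_s\ge p(\rho_s)$.

**Step 2: summing over scales.** Put $\mathcal B(s)=\mu(s)\mathcal B_{w^s}(s)$. Since $\partial_s(\mu w^s)\le-\theta\mu w^s/s$, Step 1 gives
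$$
\mathcal B'+\frac\theta s\mathcal B\le2\mu\int\nabla p(\rho)\cdot V^s.
$$
Because $\rho$ is smooth and positive, $\mathcal B(s)=O(s\mu(s))\to0$ as $s\to0$. Also $\mathcal B(1)\ge0$. Hence
$$
\theta\int_0^1\mathcal B\,\frac{ds}s\le2\int\nabla p(\rho)\cdot V.
$$

If $\Lambda=\max(\lambda,r)\ge\eta_s$, then $w^s(\Lambda)\ge a(\Lambda)/(2\Lambda)$. So (4.2) and (2.3) give, for all $\lambda,r$,
$$
|h(\lambda)-h(r)|^2\le6\,\Phi_{w^s}(\lambda,r)+h(\eta_s)^2\,\mathbf 1_{\lambda<1/2}.
$$
The mean minimizes the quadratic deviation, and $|\{\rho<1/2\}|\lesssim Y$. Therefore
$$
\tfrac12\omega(2s)^2=\iint G_s(z)\,|H(x+z)-G_s*H(x)|^2\,dz\,dx\le6\,\mathcal B_{w^s}(s)+C\eta_s^{2\gamma-2}Y.
$$
By (4.1), with $C$ independent of $\eta_0$,
$$
X_1:=\int_0^1\omega^2\mu\,\frac{ds}s\le C\int\nabla p(\rho)\cdot V+C\eta_0^{2\gamma-2}Y.\tag{4.3}
$$

**Step 3: large scales.** We have $\omega(1)^2\lesssim X_1$ and $X\lesssim X_1+\|H-h(1)\|_2^2$.

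In the periodic case, (2.5) and $\int\rho=1$ give $|H(x)-h(1)|\le2\int_{\mathbb T^N}|H(x)-H(y)|\,dy$. With (2.4) this yields
$$
Y\lesssim\|H-h(1)\|_2^2\lesssim\omega(1)^2\lesssim X_1 .
$$
A small $\eta_0$ absorbs the last term of (4.3).

In the whole-space case, (2.4) and Young's inequality give
$$
\|H-h(1)\|_2^2=\tfrac12\omega(2)^2+\|G_1*(H-h(1))\|_2^2\lesssim X_1+Y+Y^2 .
$$
Since $Y\le E_0$, the proof is complete. ∎

**Lemma 4.2 (alignment norm of the multiplier).** $[V]^2\lesssim X$.

*Proof.* **Step 1: a scalar inequality.** For $\lambda,r>0$ let
$$
\zeta(\lambda,r)=|h(\lambda)-h(r)|+h(r)\log_+^2(r/\lambda).
$$
We claim that
$$
r\,|b^s(\lambda)-b^s(r)|\le r\Big|\int_r^\lambda\frac{a(v)}v\,dv\Big|\lesssim\min\big(\zeta,\sqrt{h(r)\zeta}\big).\tag{4.4}
$$

Suppose $\lambda\ge r$. The middle term is at most $h(\lambda)-h(r)=\zeta$. If $\lambda\le2r$, then $\zeta\lesssim h(r)$ and the claim follows. If $\lambda>2r$, use $a(v)/v\le\sqrt{a(r)a(\lambda)/(rv)}$. This bounds the middle term by $C\sqrt{h(r)h(\lambda)}$, and $h(\lambda)\le2\zeta$.

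Suppose $\lambda<r$. The middle term is at most $2h(r)\log(r/\lambda)\le2\sqrt{h(r)\zeta}$. It is also $\lesssim\zeta$, because $\log(r/\lambda)\lesssim1-\lambda/r+\log^2(r/\lambda)$ and, by convexity,
$$
h(r)(1-\lambda/r)\le h(r)-h(\lambda).\tag{4.5}
$$
This proves (4.4).

Now set
$$
\Gamma_s(x)=\sup_{|x'-x|\le\sqrt s}\big(\sqrt s\,|V^s|+s|\nabla V^s|\big)(x'),\qquad B_s(x)=\int G_{2s}(x-y)\,\zeta(\rho_s(y),\rho(x))\,dy.
$$
In the convolution defining $V^s(x')$ we may subtract the constant $b^s(\rho(x))$. For $|x'-x|\le\sqrt s$ we have
$$
(\sqrt s|\nabla G_s|+s|\nabla^2G_s|)(x'-y)\lesssim G_{2s}(x-y).
$$
So (4.4) and Cauchy–Schwarz give $\rho^2\Gamma_s^2\lesssim\min(B_s^2,HB_s)$.

Since $h(\lambda)/\lambda$ is nondecreasing, $\rho(x+z)/\rho(x)\le1+|\delta_zH(x)|/H(x)$. Hence
$$
\rho(x)\rho(x+z)\Gamma_s(x)^2\lesssim B_s(x)^2+|\delta_zH(x)|^2.\tag{4.6}
$$

**Step 2: the size of $B_s$.** We claim that
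$$
\|B_s\|_2\lesssim\omega_*(s):=\sum_{j\ge0}(1+j)\,\omega(2^{-j}s).\tag{4.7}
$$
Let $\ell(x)=\log_+(\rho(x)/\rho_{s/2}(x))$. Comparison of Gaussians gives
$$
\rho_s(y)\ge2^{-N/2}e^{-|x-y|^2/2s}\rho_{s/2}(x).
$$
By (4.5), $\zeta\lesssim|h(\lambda)-h(r)|(1+\log_+^2(r/\lambda))$. Also $|h(\lambda)-h(r)|\le h(r)$ when $\lambda<r$. Therefore
$$
\zeta(\rho_s(y),\rho(x))\lesssim\Big(1+\frac{|x-y|^2}s\Big)^2|h(\rho_s(y))-H(x)|+H(x)\ell(x)^2.
$$
By (2.5) this gives $B_s\lesssim A_{4s}+H\ell^2$.

If $\ell\le1$, then $H\ell^2\lesssim|h(\rho_{s/2})-H|\le2A_{s/2}$.

If $\ell>1$, use $G_{s/2}\le2^{N/2}G_s$ repeatedly. For $1\le j\le1+\ell/N$ it gives
$$
\rho_{2^{-j}s}\le2^{(j-1)N/2}e^{-\ell}\rho\le e^{-1/2}\rho .
$$
For each such $j$, (4.5) and (2.5) give $H\lesssim A_{2^{-j}s}$. These indices $j$ sum to at least $c\ell^2$.

In both cases $H\ell^2\lesssim\sum_{j\ge1}jA_{2^{-j}s}$, and (3.1) proves (4.7). Since $\mu(2^js)\le2^{-j\theta}\mu(s)$, Minkowski's inequality also gives
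$$
\int_0^\infty\omega_*^2\,\mu\,\frac{ds}s\lesssim X.\tag{4.8}
$$

**Step 3: summation.** Fix $z$ and put $\tau=|z|^2$. If $\tau\le s$, then $|\delta_zV^s(x)|\le|z|\Gamma_s(x)/s$. If $\tau>s$, then $|\delta_zV^s(x)|\le(\Gamma_s(x)+\Gamma_s(x+z))/\sqrt s$. By (4.6) for $\pm z$, (4.7) and (3.1),
$$
\Big(\int\rho(x)\rho(x+z)|\delta_zV^s|^2dx\Big)^{1/2}\lesssim\begin{cases}s^{-1/2}\,\omega_*(\tau),&s<\tau,\\ \sqrt\tau\,s^{-1}\omega_*(s),&s\ge\tau.\end{cases}
$$
Since $\sigma<1/2$, (2.1) gives $\int_0^\tau\mu s^{-1/2}ds\lesssim\sqrt\tau\,\mu(\tau)$. Integrate the last display against $\mu\,ds$, square, and integrate against $\phi(z)\,dz$:
$$
[V]^2\lesssim\int_0^\infty\frac1{\mu(\tau)}\Big(\mu(\tau)\omega_*(\tau)+\int_\tau^\infty\mu\,\omega_*\frac{ds}s\Big)^2\frac{d\tau}\tau.
$$
For $s\ge\tau$ we have $\mu(s)/\mu(\tau)\le(\tau/s)^\theta$. Young's convolution inequality in $L^2(d\tau/\tau)$, applied to $\mu^{1/2}\omega_*$, and (4.8) finish the proof. ∎

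## 5. The enthalpy estimate

Let $\bar u(t)=\int m$ in the periodic case and $\bar u=0$ in the whole-space case. Set
$$
\mathcal E=\int\tfrac12\rho|u-\bar u|^2+\Pi(\rho),\qquad M=\int m\cdot V.
$$

**Proposition 5.1.** *Solutions of (2.6) satisfy*
$$
|M|\lesssim\mathcal E,\qquad M'+cX\le C(D+Q)+e_n(t),
$$
*where $e_n\ge0$ and $\int_0^Te_n\to0$ as $n\to\infty$, for every $T$.*

*Proof.* Write $W_s=w^s(0)=\sup_\lambda w^s$. Then $W_s\lesssim s^{-k(3-\gamma)}$. By (2.1) and (4.1), for $s\le1$,
$$
\mu W_s\log(e/s)\lesssim s^{\sigma-1}\le\nu,\qquad W_s\lesssim s^{-1/4},\qquad\int_0^1\mu\,(W_s/s)^{1/2}ds\lesssim1.\tag{5.1}
$$

**The bound on $M$.** We have $\int\rho V^s=\int\rho_s\nabla b^s(\rho_s)=0$. Hence $M=\int\rho(u-\bar u)\cdot V$.

Let $f=G_{2s}*|\rho-1|$. Then $\rho_s\lesssim1+f$ and $|\nabla\rho_s|\lesssim f/\sqrt s$. By Jensen's inequality and (2.4),
$$
\int\rho|V^s|^2\le\int\rho_s\,w^s(\rho_s)^2|\nabla\rho_s|^2\le W_s\int a(1+\rho_s)|\nabla\rho_s|^2\lesssim\frac{W_s}s\int\Pi(1+f)\lesssim\frac{W_s}sY.
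$$
By (5.1), $\int\rho|V|^2\lesssim Y$. Thus $|M|\lesssim\mathcal E$.

**The derivative of $M$.** Write $M=\int_0^1\mu M^s\,ds$, where
$$
M^s=\int m_s\cdot\nabla b^s(\rho_s)=-\int\beta^s(\rho_s)\operatorname{div}\tilde u_s,\qquad\beta^s(\lambda)=\int_0^\lambda v\,w^s(v)\,dv\le W_s\lambda^2.
$$
Convolve (2.6) with $G_s$, and write the convective flux as $\rho_s\tilde u_s\otimes\tilde u_s+R_s$. The derivative of $M^s$ is linear in $(\partial_t\rho_s,\partial_tm_s)$, so we may treat the terms separately.

*Transport.* The fluxes $\rho_s\tilde u_s$ and $\rho_s\tilde u_s\otimes\tilde u_s$ alone give
$$
(\partial_t+\tilde u_s\cdot\nabla)\rho_s=-\rho_s\operatorname{div}\tilde u_s,\qquad(\partial_t+\tilde u_s\cdot\nabla)\operatorname{div}\tilde u_s=-\operatorname{tr}\big((\nabla\tilde u_s)^2\big).
$$
Their contribution to $(M^s)'$ is
$$
\int\big(\rho_s^2w^s(\rho_s)-\beta^s(\rho_s)\big)(\operatorname{div}\tilde u_s)^2+\beta^s(\rho_s)\operatorname{tr}\big((\nabla\tilde u_s)^2\big)\lesssim W_s\|\rho_s\nabla\tilde u_s\|_2^2.
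$$
By (5.1) and (3.3), they contribute at most $CD$ to $M'$.

*Reynolds stress.* Its contribution to $(M^s)'$ is $\int R_s:\nabla^2b^s(\rho_s)\lesssim W_s\int S_s\operatorname{tr}R_s$. We use (3.5), (5.1), (3.3) and $\operatorname{tr}R_s\le(\rho|u-\bar u|^2)_s$. The contribution to $M'$ is then at most
$$
CD+C\|G_4*\rho\|_\infty\int\rho|u-\bar u|^2.
$$
In the whole-space case $\|G_4*\rho\|_\infty\lesssim1+Y^{1/2}$, so the last term is $\lesssim Q$. In the periodic case $\|G_4*\rho\|_\infty\lesssim1$. There the periodized kernel is bounded below, so
$$
\int\rho|u-\bar u|^2=\frac12\iint_{\mathbb T^N\times\mathbb T^N}\rho(x)\rho(y)|u(x)-u(y)|^2\lesssim D.\tag{5.2}
$$

*Pressure and alignment.* By Lemmas 4.1 and 4.2, these contribute
$$
-\int\nabla p(\rho)\cdot V-\langle u,V\rangle\le-cX+CQ+CX^{1/2}D^{1/2}\le-\tfrac c2X+C(D+Q).
$$

*Artificial viscosity.* Its contribution to $(M^s)'$ is $\varepsilon$ times the integral in (3.6), with $g=u$ and $b=b^s$.

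Let $\Psi(\lambda)=\int_0^\lambda\sqrt a$, so that $\|\nabla\Psi(\rho)\|_2^2\le F$. By (2.2),
$$
|\delta_z\rho|\lesssim|\delta_z\Psi(\rho)|+|\delta_z\Psi(\rho)|^{2/3}.
$$
The torus has volume at most $n^N$. So (3.4) gives $\|S_s\|_2\lesssim n^Ns^{-2/3}(1+F^{1/2})$ for $s\le1$. By (3.3), the contribution to $M'$ is at most
$$
C\varepsilon n^N(1+F^{1/2})D^{1/2}\Big(\int_0^1s\mu^3W_s^2\,s^{-4/3}ds\Big)^{1/2}.
$$
The integrand is $\lesssim n^3s^{-5/6-3\theta}$, which is integrable because $\theta<1/20$. This is the purpose of the added kernel. The contribution is therefore at most $D+Cn^{2N+3}\varepsilon^2(1+F)$. By (2.7), the last term tends to zero in $L^1(0,T)$.

*Drag.* We have $b^s(\lambda)\lesssim n\log(1+\lambda/\eta_s)$ and $\|\rho_s\|_\infty\le C(E_0)s^{-N/2}$. Hence
$$
\|V\|_\infty\le C(E_0)\,n\int_0^1s^{-\sigma-1/2}\log(e/s)\,ds\le C(E_0)\,n .
$$
The drag contributes at most $C(E_0)nZ$, which tends to zero in $L^1(0,T)$ by (2.8). ∎

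Integrating in time and using (2.7), we obtain
$$
\int_0^TX\,dt\le C(E_0+TQ)+o(1)\qquad(n\to\infty).\tag{5.3}
$$

In the periodic case $\mathcal E=E-|\bar u|^2/2$ and $|\bar u'|\le Z$. Hence $\mathcal E'\le-D+\sqrt{2E_0}\,Z$. By (5.2) and Lemma 4.1, $\mathcal E\lesssim D+X$.

For a small fixed $c_0>0$, the quantity $\mathcal E+c_0M$ is comparable to $\mathcal E$. Its derivative is at most $-c(D+X)$, plus a term tending to zero in $L^1(0,T)$. Gronwall's lemma gives, for fixed $t$ and $T$,
$$
\mathcal E(t)\le Ce^{-ct}\mathcal E(0)+o(1),\qquad\int_0^TX\,dt\le C\mathcal E(0)+o(1).\tag{5.4}
$$

## 6. Proof of Theorems 1 and 2

We restore the index $n$, regard all functions as defined on $\mathbb R^N$, and pass to subsequences freely. Fix $T$ and a ball $B$. Constants may now depend on $E_0$, $T$, $B$ and the test function, but not on $n$. In the whole-space case, compactly supported test functions are periodized for large $n$.

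**Step 1: weak limits.** By (2.7), $(\rho_n,m_n)$ is bounded in $L^2\times L^{4/3}$ on unit balls, uniformly in the ball and in time. Hence, for a test field $\psi$ and $0<\ell<1$:

- **(a)** $[\psi]_n^2\le C$;
- **(b)** the added kernel contributes at most $C/n$ to $[\psi]_n^2$;
- **(c)** the regions $|z|<\ell$ and $|z|>1/\ell$ contribute at most $C\ell^{2\theta}$ to $[\psi]_n^2$.

The time derivatives of $\rho_n$ and $m_n$, paired with a test function, are bounded by $C(1+D_n^{1/2}+Z_n)$. By (2.7), (2.8) and Arzelà–Ascoli, $(\rho_n,m_n)(t)$ converges weakly, locally uniformly in $t$. The limit $(\rho,m)$ is weakly continuous and takes the prescribed data. For each $s>0$, $G_s*(\rho_n,m_n)\to(\rho_s,m_s)$ locally uniformly in $(t,x)$.

**Step 2: density and pressure.** By (5.3), (3.2) and (2.1), $H_n$ is bounded in $L^2(0,T;H^\theta(B))$. It is also bounded in $L^\infty(0,T;L^1(B))$.

By (2.2) and (2.3), $|\delta_z\rho_n|\lesssim|\delta_zH_n|+|\delta_zH_n|^{1/2}$. So $\rho_n-G_s*\rho_n\to0$ in $L^2((0,T)\times B)$ as $s\to0$, uniformly in $n$. With Step 1 this gives $\rho_n\to\rho$ in $L^2_{loc}$ and a.e.

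Sobolev embedding and interpolation bound $H_n$ in $L^r((0,T)\times B)$ for some $r>2$. Since $p_n(\rho_n)\lesssim1+H_n^2$, Vitali's theorem gives $p_n(\rho_n)\to\kappa\rho^\gamma$ in $L^1_{loc}$.

**Step 3: momentum.** Norms in this step are over $(0,T)\times B$. We have
$$
|(G_s*\rho_n)m_n-\rho_n(G_s*m_n)|(x)\le\int G_s(z)\rho_n(x)\rho_n(x+z)|\delta_zu_n(x)|\,dz.
$$
Since $G_s\lesssim s^{\alpha/2}\phi_n$, Cauchy–Schwarz bounds the $L^1$ norm of the right side by $Cs^{\alpha/4}$. By Steps 1 and 2,
$$
\limsup_n\|\rho_sm_n-\rho m_s\|_1\le Cs^{\alpha/4}.
$$
The same bound holds for $\rho_sm-\rho m_s$, by weak lower semicontinuity.

Now split according to whether $\rho_s\ge\lambda$. On $\{\rho_s<\lambda\}$ use $|m_n|=\sqrt{\rho_n}\,|\sqrt{\rho_n}u_n|$. This gives
$$
\limsup_n\|m_n-m\|_1\le C\frac{s^{\alpha/4}}\lambda+C\big(\lambda+\|\rho-\rho_s\|_1\big)^{1/2}.
$$
Let $s\to0$ and then $\lambda\to0$. We conclude that $m_n\to m$ in $L^1_{loc}$ and a.e.

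By Fatou's lemma, $m=0$ a.e. on $\{\rho=0\}$. Set $u=m/\rho$ on $\{\rho>0\}$ and $u=0$ elsewhere. Then $u_n\to u$ a.e. on $\{\rho>0\}$.

**Step 4: the estimates.** For $n\ge j$ we have $\Pi_n\ge\Pi_j$, and $|m|^2/(2\rho)+\Pi_j(\rho)$ is convex. Weak lower semicontinuity, followed by $j\to\infty$, gives $E(t)\le\liminf E_n(t)$ for every $t$. Fatou's lemma handles the dissipation. This proves the energy inequality.

In the periodic case $\bar u_n(t)\to\int m_0$, and $\mathcal E_n(0)\le\mathcal E(0)$. So the decay estimate in (5.4) passes to the limit.

Finally, $\mu_n(|z|^2)\to|z|^{-2\sigma}$ and $H_n\to\frac{\kappa\gamma}{\gamma-1}\rho^{\gamma-1}$ a.e. Fatou's lemma in (3.2), with (5.3) and (5.4), gives both Sobolev estimates.

**Step 5: alignment.** By (b), (c) and Cauchy–Schwarz, the added kernel and the regions $|z|<\ell$, $|z|>1/\ell$ contribute $O(n^{-1/2}+\ell^\theta)$ to $\int_0^T\langle u_n,\psi\rangle_n\,dt$. The same bound on these regions holds for the limit.

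On the remaining region the kernel is bounded, and
$$
\rho_n(x)\rho_n(x+z)\,\delta_zu_n(x)=\rho_n(x)m_n(x+z)-\rho_n(x+z)m_n(x).
$$
This converges in $L^1$, because $\rho_n$ and $m_n$ converge in $L^2_tL^1_{loc}$. Letting $n\to\infty$ and then $\ell\to0$ identifies the alignment force.

**Step 6: convection.** Fix a smooth $f:\mathbb R^N\to\mathbb R^N$ with $f(v)=0$ for $|v|\le1$ and $f(v)=v$ for $|v|\ge2$. Put $f_K(v)=Kf(v/K)$. Then $|Df_K|\le C$ and $|D^2f_K|\le C/K$.

Let $\psi$ be a test field supported in $0<t<T$, and put $g_n=Df_K(u_n)^{\mathsf T}\psi$. Omitting $n$, the chain rule applied to (2.6) gives
$$
\begin{aligned}
\partial_t(\rho f_K(u))+\operatorname{div}(f_K(u)\otimes m)={}&Df_K(u)\big(m\mathcal L\rho-\rho\mathcal Lm-\nabla p-\varepsilon|u|^{q-2}u\big)\\
&+\varepsilon\Delta(\rho f_K(u))-\varepsilon\rho\sum_iD^2f_K(u)(\partial_iu,\partial_iu).
\end{aligned}
$$
Test this with $\psi$. We have $\int\rho_n|f_K(u_n)|\le C/K$. By (2.7), the last term also contributes at most $C/K$. Lemma 3.2 controls the pressure term. Therefore
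$$
\Big|\iint f_K(u_n)\otimes m_n:\nabla\psi\Big|\le\frac CK+C\int_0^TZ_n\,dt+C\int_0^T(X_n+D_n)^{1/2}[g_n]_n\,dt.\tag{6.1}
$$

Next,
$$
|\delta_zg_n(x)|\le CK^{-1}|\delta_zu_n(x)|+C|\delta_z\psi(x)|\,\mathbf 1_{|u_n(x)|\ge K}.
$$
For the second term use (c) when $|z|<\ell$. When $|z|\ge\ell$, use $\int_{|z|\ge\ell}\phi_n(z)\rho_n(x+z)\,dz\le C_\ell$ and $\int_{\{|u_n|\ge K\}}\rho_n\le CK^{-2}$. This yields
$$
\int_0^T[g_n]_n^2\,dt\le C\ell^{2\theta}+C_\ell K^{-2},
$$
uniformly in $n$. Since $\ell$ is arbitrary, (6.1), (5.3) and (2.8) give
$$
\lim_{K\to\infty}\limsup_{n\to\infty}\Big|\iint f_K(u_n)\otimes m_n:\nabla\psi\Big|=0.\tag{6.2}
$$

For fixed $K$ the map $v\mapsto v-f_K(v)$ is bounded and continuous. By Step 3,
$$
(u_n-f_K(u_n))\otimes m_n\to(u-f_K(u))\otimes m\quad\text{in }L^1_{loc}.
$$
As $K\to\infty$, the right side tends to $\rho u\otimes u$ by dominated convergence. Together with (6.2), this proves
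$$
\operatorname{div}(\rho_nu_n\otimes u_n)\to\operatorname{div}(\rho u\otimes u)\quad\text{in distributions.}
$$

The artificial viscosity and the drag tend to zero in distributions. Thus $(\rho,m)$ solves (1.1). A diagonal argument in $T$ and $B$ completes the proof of both theorems. ∎
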